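\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6in,8.6in},centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal G}
\newcommand{\Sub}{\mathcal S}
\newcommand{\dV}{\,d\mathcal V}
\newcommand{\kk}{\mathsf k}

\begin{document}

\title[Large-time behaviour of the porous medium equation]{Large-time behaviour of the porous medium equation on negatively curved manifolds:\\ Green balls, entropy and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Porous medium equation; asymptotics of solutions; Green function; free boundary; sublinear elliptic equations; Kaimanovich entropy; symmetric spaces.}

\begin{abstract}
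We determine the exact large-time behaviour of nonnegative solutions of the porous medium equation $u_t=\Delta(u^m)$, with finite measure data, on every complete manifold with a spectral gap. This includes all Cartan-Hadamard manifolds whose sectional curvatures are bounded above by a negative constant. No symmetry and no lower curvature bound are required. At each point the solution is asymptotic to a profile that does not depend on the datum, obtained by solving a sublinear elliptic problem in a superlevel set of the Green function. In pinched negative curvature, for compactly supported data, we obtain uniform asymptotics and locate the free boundary up to a bounded distance. On any nonparabolic regular covering of a compact manifold we prove that $t\,u^{m-1}/\log t\to 1/(m(m-1)h)$, where $h$ is the Kaimanovich entropy. On the universal covering of a compact negatively curved manifold we compute $t\,u^{m-1}$ up to a bounded error. The expansion contains a $\log\log t$ term, which vanishes if and only if the covering is a symmetric space.
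\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the behaviour as $t\to\infty$ of nonnegative solutions to the Cauchy problem for the \emph{porous medium equation}
\begin{equation}\label{pme}
\begin{cases}
u_t=\Delta(u^m) & \textrm{in } M\times(0,\infty)\,,\\
u=\mu & \textrm{on } M\times\{0\}\,.
\end{cases}
\end{equation}
Here $m>1$, $\mu$ is a finite positive Radon measure and $M$ is a complete Riemannian manifold of dimension $N\ge2$. The case of main interest is that of negatively curved Cartan-Hadamard manifolds.

\smallskip

In $\mathbb R^N$ every such solution approaches the Barenblatt solution of the same mass \cite{FK,Vaz07}, a fact that rests on scale invariance. On Cartan-Hadamard manifolds, the existence and uniqueness theory for \eqref{pme} is due to Grillo, Muratori and Punzo \cite{GMP}. They also showed that the solution $\mathcal B_x$ with datum $\delta_x$ determines the Green function, through the identity $G(x,y)=\int_0^\infty\mathcal B_x^m(y,t)\,dt$.

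To our knowledge, an asymptotic profile in negative curvature has been identified in two main situations. On the hyperbolic space $\mathbb H^N$, V\'azquez \cite{VazH} used radial symmetry to show that $t\,\mathcal B_o^{m-1}$ behaves like the cone
\begin{equation}\label{cone}
\frac1{m(N-1)}\left[\frac{\log t}{(m-1)(N-1)}-d(o,\cdot)+b\right]_+ .
\end{equation}
When the curvature diverges to $-\infty$ superquadratically, Grillo, Muratori and V\'azquez \cite{GMV2} proved convergence to a separable solution, as happens in bounded domains \cite{AP}. Otherwise the known results are estimates. The bound $\|u(t)\|_\infty^{m-1}\le C\log t/t$ holds on Cartan-Hadamard manifolds with a spectral gap \cite{GM}. Upper and lower bounds of the same order, with different constants, hold if the curvature is comparable to $-d(o,\cdot)^{2\gamma}$ \cite{GMV}. In particular, for curvature pinched between two negative constants, the size of the solution and the radius of its support were known only up to multiplicative factors.

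\smallskip

Our purpose is to find the exact behaviour without any symmetry. The answer is expressed through \emph{Green balls}, namely superlevel sets of $G$, in place of geodesic balls. Let $s=[(m-1)t]^{1/(m-1)}$ and let $w$ be the minimal positive solution of
\[
-\Delta w=w^{1/m}\quad\textrm{in }\{G(x,\cdot)>1/s\}\,.
\]
We show that, on every complete manifold with a spectral gap, \emph{every} solution of \eqref{pme} satisfies $u(x,t)\sim w(x)^{1/m}/s$. This follows from an estimate valid on all nonparabolic manifolds, which also covers the range $\gamma>-1$ of \cite{GMV}. In pinched negative curvature, and for compactly supported data, we prove a uniform version of this result. We also show that the free boundary stays at bounded distance from a Green sphere.

If $M$ is a nonparabolic regular covering of a compact manifold, of any curvature, the leading term can be computed:
\[
\lim_{t\to\infty}\frac{t\,u^{m-1}(x,t)}{\log t}=\frac1{m(m-1)h}\,,
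\]
where $h$ is the Kaimanovich entropy of the Brownian motion. On the universal covering of a compact negatively curved manifold we go further. For compactly supported data,
\[
m(m-1)h\;t\,u^{m-1}(x,t)=\log t+\Big(\frac{\Sigma^2}{2h}-1\Big)\log\log t+O(1)\,,
\]
where $\Sigma^2$ is the variance in Ledrappier's central limit theorem \cite{Led}; a corresponding formula holds uniformly in $x$. The second term has no counterpart in \eqref{cone}. By known rigidity theorems, it is absent exactly when $M$ is a symmetric space.

\smallskip

We work with the potential of $u$, as in \cite{Pierre,GMP}. The idea of combining it with the time monotonicity of \cite{BC} comes from \cite{BV}, and it was used on manifolds in \cite{BBGM,GMoP} to prove smoothing estimates. Here we trap the potential between subsolutions of the sublinear equation, for which we refer to \cite{BK,BO}. The central step is to show that $w(x)$ varies slowly with the Green ball. This is done by coupling the mean-value formula on Green spheres (see \cite{GMP,Ni}) with the Poincar\'e inequality, and it needs no pointwise information on the geometry. The two-term expansion uses barriers with two correctors, as in homogenization. We build these by averaging Ledrappier's leafwise correctors over the sphere at infinity.

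\smallskip

The picture differs from the linear one. The exponential decay rate of the heat kernel is the bottom of the spectrum (see \cite{LL} for the exact asymptotics in negative curvature), and on universal coverings it detects amenability \cite{Br}. The porous medium equation is governed by the entropy, and so it detects bounded harmonic functions. There is a discrete precedent for the role of Green balls: they describe internal diffusion limited aggregation on groups of exponential growth \cite{BB}. The entropy of a random walk is its speed in the Green distance \cite{BHM}.

\smallskip

Section \ref{Stat} contains the definitions and the statements, and Section \ref{Prel} lists the known results that we use. Section \ref{Pot} studies the sublinear equation in Green balls. The theorems on general manifolds and on coverings are proved in Section \ref{Gen}, and those in pinched negative curvature in Section \ref{Pin}.

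\section{Statements of the main results}\label{Stat}

Our standing hypothesis is the following:
\begin{equation}\tag{\it H}\label{H}
M\textrm{ is a connected, complete, nonparabolic Riemannian manifold of dimension }N\ge2\,.
\end{equation}
We denote by $G$ the minimal positive Green function, by $\mathcal V$ the Riemannian measure and by $\G^\mu:=\int_MG(\cdot,y)\,d\mu(y)$ the potential of a measure or of a function. The bottom of the Dirichlet spectrum of an open set $\Omega$ is $\lambda_1(\Omega)$. We fix $o\in M$ and set $r:=d(o,\cdot)$. The notion of solution is that of \cite{GMP}.

\begin{den}
Let $\mu\neq0$ be a finite positive Radon measure. A \emph{solution} of \eqref{pme} is a function $u\ge0$ such that
\[
u\in L^\infty((0,\infty);L^1(M))\cap L^\infty(M\times(t_0,\infty))\,,\qquad\nabla(u^m)\in L^2(M\times(t_0,\infty))\qquad\textrm{for all }t_0>0\,,
\]
the equation holds in the sense of distributions, and $\int_Mu(t)\phi\dV\to\int_M\phi\,d\mu$ as $t\to0$ for all bounded continuous $\phi$.
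\end{den}

Solutions exist for every $\mu$ on Cartan-Hadamard manifolds with $N\ge3$ \cite{GMP}, and for $\mu\in L^1\cap L^\infty$ on any complete manifold. Our results apply to every solution, so uniqueness plays no role.

Throughout the paper we write
\begin{equation}\label{s}
q:=\frac{m-1}m\,,\qquad m':=\frac m{m-1}\,,\qquad s=s(t):=[(m-1)t]^{\frac1{m-1}}\,.
\end{equation}
A relatively compact open set with smooth boundary will be called \emph{regular}. If $D$ is regular, the problem
\[
-\Delta w=w^{1/m}\ \textrm{ in }D\,,\qquad w=0\ \textrm{ on }\partial D
\]
has a unique positive solution $w_D$ (see \cite{BO}), which we extend by zero. For an arbitrary open set $\Omega$ we put
\[
w_\Omega:=\sup\{w_D:\ D\Subset\Omega\textrm{ regular}\}\in[0,\infty]\,,\qquad P_\Omega:=w_\Omega^{\,q}\,.
\]
By Lemma \ref{comp} the two definitions agree on regular sets. The \emph{Green balls} are the open sets
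\[
\Omega_s(x):=\{G(x,\cdot)>1/s\}\,,\qquad\Omega_s^\mu:=\{\G^\mu>1/s\}\,.
\]
The letters $c,C$ stand for positive constants that never depend on time. They may depend on $M$, $m$, $\mu$ and on a point that has been fixed beforehand.

\subsection{The asymptotic profile}
For $x\in M$ consider the nondecreasing functions
\[
L_x(s):=P_{\Omega_s(x)}(x)\,,\qquad\ell_x(s):=1/\lambda_1(\Omega_{2s}(x))\,.
\]
Neither involves the initial datum.

\begin{thm}\label{thmA}
Assume \eqref{H}. Let $u$ be a solution of \eqref{pme} and fix $x\in M$.

\emph{(i)} Whenever $s\ge1$ and $\ell_x(s)<\infty$, we have $L_x(s)\le C\ell_x(s)(1+\log s)$ and
\begin{equation}\label{eA}
\big|(m-1)\,t\,u^{m-1}(x,t)-L_x(s)\big|\le C\,\ell_x(s)\log\big(2+\ell_x(s)+L_x(s)\big)\,.
\end{equation}

\emph{(ii)} As $t\to\infty$, both $(m-1)\,t\,u^{m-1}(x,t)$ and $L_x(s)$ tend to $P_M(x)\in(0,\infty]$.
\end{thm}

\begin{cor}\label{corA}
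Let $M$ be complete and connected, $N\ge2$, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\lambda_1(M)>0$; this is the case if $M$ is a Cartan-Hadamard manifold with sectional curvatures bounded above by a negative constant;
\item[(b)] $M$ is a Cartan-Hadamard manifold whose radial sectional curvatures are at most $-c\,r^{2\gamma}$, and whose radial Ricci curvature is at least $-Cr^{2\gamma}$, for large $r$ and some $\gamma>-1$.
\end{itemize}
Then every solution of \eqref{pme} satisfies
\begin{equation}\label{equiv}
\lim_{t\to\infty}\frac{(m-1)\,t\,u^{m-1}(x,t)}{L_x(s)}=1\qquad\textrm{for all }x\in M\,.
\end{equation}
In particular, the ratio of any two solutions tends to $1$ at every point, whatever their masses.
\end{cor}

In case (a) the right-hand side of \eqref{eA} is $O(\log\log t)$, and this cannot be improved (Remark \ref{sharp}). The corollary fails in $\mathbb R^N$, where $\ell_x$ and $L_x$ are comparable and the profile depends on the mass.

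The next theorem describes the solution on the whole manifold. Set $\Lambda(s):=2+\sup_MP_{\Omega_s^\mu}$.

\begin{thm}\label{thmB}
Assume \eqref{H} and let $u$ be a solution of \eqref{pme}. There is $k>0$, depending only on $m$, such that, whenever $\Lambda(s)<\infty$,
\begin{equation}\label{eB}
P_{\Omega^\mu_\sigma}-1\le(m-1)\,t\,u^{m-1}(\cdot,t)\le P_{\Omega^\mu_s}+1\quad\textrm{in }M\,,\qquad\textrm{where }\sigma:=s\,\Lambda(s)^{-k}\,.
\end{equation}
On a Cartan-Hadamard manifold with sectional curvatures bounded above by a negative constant, $\Lambda(s)\le C\log s$ for $s\ge2$.
\end{thm}

\subsection{Uniform asymptotics and the free boundary}
We call $M$ \emph{pinched} if it is a Cartan-Hadamard manifold with sectional curvatures in $[-b_2^2,-b_1^2]$, for some $b_2\ge b_1>0$. We introduce the \emph{Green distance} and an associated moving coordinate:
\[
d_G(x,y):=-\log\min\{G(x,y),1\}\,,\qquad X(x,t):=\log t-(m-1)\,d_G(o,x)\,.
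\]

\begin{thm}\label{thmC}
Let $M$ be pinched and let $u$ be a solution of \eqref{pme} with $\mu$ compactly supported. Then, for all large $t$,
\begin{equation}\label{eC1}
c\,[X(x,t)-C]_+\le t\,u^{m-1}(x,t)\le C\,[X(x,t)+C]_+\qquad\textrm{for all }x\in M\,,
\end{equation}
\begin{equation}\label{eC2}
\sup_M\big|(m-1)\,t\,u^{m-1}(\cdot,t)-P_{\Omega_s^\mu}\big|\le C\log\log t\,.
\end{equation}
The Hausdorff distance between the free boundary $\partial\{u(\cdot,t)>0\}$ and the Green sphere $\{G(o,\cdot)=t^{-1/(m-1)}\}$ stays bounded as $t\to\infty$.
\end{thm}

By \eqref{eC1}, the maxima of the two functions compared in \eqref{eC2} are of order $\log t$.

\subsection{An entropy formula and a characterization of symmetric spaces}
Suppose that $M$ is a regular Riemannian covering of a compact manifold, and let $p_t$ be the kernel of $e^{t\Delta}$. The \emph{Kaimanovich entropy} \cite{Kai} is the number
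\[
h:=-\lim_{t\to\infty}\frac1t\int_Mp_t(x,y)\log p_t(x,y)\dV(y)\in[0,\infty)\,,
\]
which does not depend on $x$.

\begin{thm}\label{thmD}
Let $M$ be a connected nonparabolic regular covering of a compact manifold. Then, for every solution of \eqref{pme} and every $x\in M$,
\begin{equation}\label{eD}
\lim_{t\to\infty}\frac{t\,u^{m-1}(x,t)}{\log t}=\lim_{t\to\infty}\frac{t\,\|u(t)\|_\infty^{m-1}}{\log t}=\frac1{m(m-1)h}\,,
\end{equation}
where $1/0=\infty$. The limit is finite if and only if $M$ carries a nonconstant bounded harmonic function.
\end{thm}

There are compact manifolds with amenable fundamental group whose universal covering has $h>0$ \cite{Er}, and these coverings have $\lambda_1(M)=0$ \cite{Br}. Hence the decay rate found in \cite{GM} does not force a spectral gap.

Now let $M$ be the universal covering of a compact manifold of negative sectional curvature, and let $\omega_t$ be the diffusion generated by $\Delta$. Then $h>0$ and, by \cite{Led}, $(d_G(\omega_0,\omega_t)-ht)/\sqrt t$ converges in law to a centred Gaussian variable. We denote its variance by $\Sigma^2$; an analytic expression is given in (L3) below.

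\begin{thm}\label{thmE}
Let $M$ be the universal covering of a compact manifold of negative sectional curvature, and let $u$ be a solution of \eqref{pme} with $\mu$ compactly supported. Then, as $t\to\infty$,
\begin{equation}\label{eE}
m(m-1)h\;t\,u^{m-1}=X_++\Big(\frac{\Sigma^2}{2h}-1\Big)\log(1+X_+)+O(1)\qquad\textrm{uniformly on }M\,.
\end{equation}
Consequently, given any $x\in M$, the function $t\,u^{m-1}(x,t)-c\log t$ is bounded as $t\to\infty$ for some constant $c$ if and only if $M$ is a symmetric space of rank one.
\end{thm}

On $\mathbb H^N$ one has $h=(N-1)^2$, $\Sigma^2=2h$ and $d_G=(N-1)d+O(1)$, so that \eqref{eE} agrees with \eqref{cone}.

\section{Preliminaries in analysis on manifolds}\label{Prel}

\subsection{Green functions and subsolutions}
Assume \eqref{H}. For a regular domain $D$ we denote by $G_D$ its Green function and by $\G_D^f$ the corresponding potential of $f$, both extended by zero. We have $G_D<G$ off the diagonal, and $G_D\uparrow G$ as $D\uparrow M$. The function $G(x,\cdot)$ is bounded outside each neighbourhood of $x$, and it has the Euclidean singularity at $x$ (see \cite{Grig}). Since $\G^\mu$ is positive and superharmonic, comparison with $G_D(x,\cdot)$ outside a small ball gives, for each fixed $x$,
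\begin{equation}\label{lowG}
\G^\mu\ge c\min\{G(x,\cdot),1\}\,.
\end{equation}

We shall often use the equivalence of distributional and viscosity inequalities (see e.g.~\cite{Ish}):
\begin{itemize}
\item[(V)] if $z$ and $f$ are continuous in an open set, then $-\Delta z\le f$ in the sense of distributions if and only if $-\Delta\phi(y)\le f(y)$ whenever $\phi\in C^2$ and $z-\phi$ has a local maximum at $y$.
\end{itemize}

\subsection{The porous medium equation}
The following facts are standard; see \cite{Vaz07}, \cite{BC} and \cite[Sections 5.1, 5.3]{GMP}. A solution $u$ is continuous for $t>0$, it is smooth where it is positive, and $\|u(t)\|_1\le\mu(M)$. Let $t_0>0$ and let $D_j\uparrow M$ be regular domains. Let $u_j$ solve the equation in $D_j\times(t_0,\infty)$, with zero boundary values and $u_j(t_0)=u(t_0)$. Then, pointwise for $t>t_0$,
\begin{equation}\label{approx}
u_j\uparrow u\,,\qquad t\mapsto(t-t_0)^{\frac1{m-1}}u_j(\cdot,t)\ \textrm{ is nondecreasing}\,,\qquad\G_{D_j}^{u_j(t)}=\int_t^\infty u_j^m(\cdot,t')\,dt'\,.
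\end{equation}
The limit of $u_j$ is identified with $u$ by Ole\u{\i}nik's uniqueness theorem for bounded energy solutions. The only geometric ingredient there is the density of $C_c^\infty(M)$ in $H^1(M)$, which follows from completeness.

\subsection{Coverings}
Let $M$ be a regular covering of a compact manifold, with deck group $\Gamma$.
\begin{itemize}
\item[(C1)] For all $x$ and $\varepsilon>0$, the integral of $p_t(x,\cdot)$ over the set $\{e^{-(h+\varepsilon)t}<p_t(x,\cdot)<e^{-(h-\varepsilon)t}\}$ tends to $1$ as $t\to\infty$ \cite{Kai}.
\item[(C2)] We have $h>0$ if and only if there is a nonconstant bounded harmonic function. In that case $M$ has exponential volume growth \cite{Kai}.
\item[(C3)] The bound $\sup_{x,y}p_t(x,y)\le C_nt^{-n/2}$, $t\ge1$, holds with $n=3$ if $M$ is nonparabolic, and with every $n$ if $M$ has exponential growth (Varopoulos; see \cite{SC}).
\item[(C4)] If $t\ge1$, $1\le t'-t\le2$ and $d(x,x')\le R$, then $p_t(x,y)\le C_R\,p_{t'}(x',y)$ \cite{LY}. In particular $G\ge c\,p_t$ for all $t\ge1$.
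\end{itemize}

\subsection{Pinched manifolds}
Let $M$ be pinched, with sphere at infinity $\partial M$. Balls of a given radius are uniformly bi-Lipschitz to Euclidean ones, and elliptic regularity in harmonic coordinates gives
\begin{equation}\label{grad}
|\nabla\phi(y)|\le C\sup_{B(y,1)}\big(|\phi|+|\Delta\phi|\big)\qquad\textrm{for all }y\in M,\ \phi\in C^2(M)\,.
\end{equation}
The heat kernel lies between those of the space forms of curvature $-b_2^2$ and $-b_1^2$, and the upper estimate needs only the upper curvature bound \cite{Ch}. By \cite{AS,An} and the Harnack inequality, for all $x,y,z$,
\begin{equation}\label{dG}
d_G(x,y)\ge c\,d(x,y)-C\,,\qquad|d_G(x,z)-d_G(y,z)|\le C(1+d(x,y))\,,
\end{equation}
\begin{equation}\label{anc}
|d_G(x,z)-d_G(x,y)-d_G(y,z)|\le C\qquad\textrm{if $y$ lies on the geodesic segment }[x,z]\,.
\end{equation}
Moreover the logarithm of the Martin kernel,
\[
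\kk(y,\xi):=\lim_{z\to\xi}\big[d_G(o,z)-d_G(y,z)\big]\,,
\]
exists and is continuous on $M\times\partial M$, and $e^{\kk(\cdot,\xi)}$ is harmonic. Derivatives will always act on the first variable. Thus $\Delta\kk=-|\nabla\kk|^2$, and $|\nabla\kk|\le C$ by \eqref{grad} and the Harnack inequality.

The Gromov product $(y|z)_x:=\frac12[d(x,y)+d(x,z)-d(y,z)]$ extends continuously to $y,z\in M\cup\partial M$, and (see \cite{BH})
\begin{equation}\label{grom}
d(x,[y,z])\le(y|z)_x+C\,,\qquad(y|z)_x\ge\min\{(y|y')_x,(y'|z)_x\}-C\,.
\end{equation}
If $\vartheta$ is the angle at $o$ between $y$ and $\xi$, comparison with the hyperbolic law of cosines yields $e^{b_1(y|\xi)_o}\le\sqrt2/\sin(\vartheta/2)$. Let $\nu$ be the probability measure on $\partial M$ induced by the uniform measure on the unit sphere of $T_oM$. It follows that
\begin{equation}\label{vis}
\sup_{y\in M}\int_{\partial M}e^{\frac{b_1}2(y|\xi)_o}\,d\nu(\xi)<\infty\,.
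\end{equation}

Finally, suppose that $M$ is the universal covering of a compact negatively curved manifold. A function $\Phi(y,\xi)$, or a vector field $\Phi(y,\xi)\in T_yM$, will be called \emph{H\"older} if it is continuous and $\Gamma$-invariant, hence bounded, and if $|\Phi(y,\xi)-\Phi(y,\eta)|\le Ce^{-\varepsilon(\xi|\eta)_y}$ for some $\varepsilon>0$. The following results can be found in \cite{Led}; see also \cite[Section 2]{LS} and \cite{Kim}.
\begin{itemize}
\item[(L1)] The field $\nabla\kk$ is H\"older.
\item[(L2)] Let $\mathbf m$ be the harmonic probability measure on $(M\times\partial M)/\Gamma$. For every H\"older function $\Phi$ there is a H\"older function $\Psi$, of class $C^2$ in $y$, with $\Delta\Psi=\Phi-\int\Phi\,d\mathbf m$.
\item[(L3)] We have $h=\int|\nabla\kk|^2d\mathbf m$. If $\chi$ is a H\"older solution of $\Delta\chi=|\nabla\kk|^2-h$, then $\Sigma^2=2\int|\nabla\kk+\nabla\chi|^2d\mathbf m$.
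\item[(L4)] We have $\Sigma^2\ge2h$, with equality if and only if $M$ is asymptotically harmonic.
\end{itemize}
By \cite{FL,BFL,BCG}, such a manifold is asymptotically harmonic if and only if it is a symmetric space of rank one.

\section{Auxiliary results on the sublinear equation in Green balls}\label{Pot}

In this section we assume only \eqref{H}.

\subsection{Truncation and comparison of subsolutions}
Let $\Sub$ be the set of continuous, compactly supported functions $z\ge0$ that satisfy $-\Delta z\le z^{1/m}$ in $M$ in the sense of distributions. By (V) it is enough to check the inequality in $\{z>0\}$, because a function touching $z$ from above at a zero has a local minimum there. In particular $w_D\in\Sub$ for regular $D$. The class $\Sub$ is stable under multiplication by constants in $[0,1]$.

\begin{lem}\label{trunc}
Let $z\in\Sub$, and let $H\ge0$ be continuous in $M$ and superharmonic in $\{z>H\}$. Then $\tilde z:=(z^q-H^q)_+^{m'}$ belongs to $\Sub$.
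\end{lem}
\begin{proof}
Let $\tilde z-\phi$ have a local maximum at a point $y$ with $\tilde z(y)>0$. If $H(y)=0$, then $H$ vanishes near $y$ and there is nothing to prove. Otherwise $\theta:=(\tilde z(y)/z(y))^q\in(0,1)$. By convexity,
\[
z\le(\tilde z^q+H^q)^{m'}\le\theta^{1-m'}\tilde z+(1-\theta)^{1-m'}H\,,
\]
with equalities at $y$. Hence $\theta^{m'-1}z-(\frac\theta{1-\theta})^{m'-1}H-\phi$ also has a local maximum at $y$. By (V),
\[
-\Delta\phi(y)\le\theta^{m'-1}z(y)^{1/m}=\tilde z(y)^{1/m}\,.\qedhere
\]
\end{proof}

\begin{lem}\label{comp}
For every open set $\Omega$,
\[
w_\Omega=\sup\{z\in\Sub:\ z=0\textrm{ outside }\Omega\}\,.
\]
If $\overline w\in C^2(\Omega)$ is positive and $-\Delta\overline w\ge\overline w^{1/m}$, then $w_\Omega\le\overline w$ in $\Omega$.
\end{lem}
\begin{proof}
Let $z\in\Sub$ vanish outside $\Omega$. By Lemma \ref{trunc}, $z_\varepsilon:=(z^q-\varepsilon)_+^{m'}$ belongs to $\Sub$, and its support is a compact subset of $\Omega$. Suppose that $\theta:=\max z_\varepsilon/\overline w>1$. At a maximum point (V) gives $\theta\,\overline w^{1/m}\le(\theta\,\overline w)^{1/m}$, which is impossible. So $z_\varepsilon\le\overline w$, and therefore $z\le\overline w$. The same argument with $\overline w=w_D$, where $\operatorname{supp}z_\varepsilon\subset D\Subset\Omega$, gives $z\le w_\Omega$. Since $w_D\in\Sub$, both assertions follow.
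\end{proof}

The next lemma relates $P_\Omega$ to the heat semigroup. Its last inequality is a form of a lower bound from \cite{BK}.

\begin{lem}\label{exit}
Let $\Omega$ be open, $T>0$ and $\eta:=\sup_Me^{T\Delta}\mathbf 1_\Omega$. Then
\begin{equation}\label{up}
\sup_MP_\Omega\le\sup_M\G^{\mathbf 1_\Omega}\,,\qquad\textrm{and}\qquad\sup_MP_\Omega\le\frac{qT}{1-\eta^q}\quad\textrm{if }\eta<1\,.
\end{equation}
Moreover, for all $x\in M$ and $\sigma>0$,
\begin{equation}\label{low}
L_x(\sigma)\ge q\int_M\big(G(x,\cdot)-1/\sigma\big)_+\dV\,.
\end{equation}
Finally, if $D$ is regular and $E_D:=\G_D^1$, then $P_D\ge qE_D$.
\end{lem}
\begin{proof}
Let $D\Subset\Omega$ be regular. We have $w_D\le(\max w_D)^{1/m}\G^{\mathbf 1_\Omega}$, which gives the first bound. Next, let $\Delta_D$ be the Dirichlet Laplacian and $\varphi(t):=e^{t\Delta_D}w_D(x)$, with $x\in D$. By Jensen's inequality, $\varphi'=-e^{t\Delta_D}(w_D^{1/m})(x)\ge-\varphi^{1/m}$. Thus
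\[
P_D(x)=\varphi(0)^q\le qT+\varphi(T)^q\le qT+\eta^q\max P_D\,,
\]
and the second bound follows.

For any regular $D$ the function $z:=(qE_D)^{m'}$ satisfies $-\Delta z\le(qE_D)^{m'-1}=z^{1/m}$ in $D$. Hence $P_D\ge qE_D$ by Lemma \ref{comp}. We apply this to $D=\{g>a\}\subset\Omega_\sigma(x)$, where $g=G_{D'}(x,\cdot)$ for a regular domain $D'\ni x$ and $a>1/\sigma$ is a regular value of $g$. In this case $E_D(x)=\int(g-a)_+\dV$. Letting $a\downarrow1/\sigma$ and $D'\uparrow M$ we get \eqref{low}.
\end{proof}

\subsection{Mean values on Green spheres and slow variation}
We fix $x\in M$ and drop the subscript in $L_x$ and $\ell_x$. We say that $F=\G_D^f$ is an \emph{admissible potential} if $D\ni x$ is a regular domain, $f\in L^\infty(D)$, $f\not\equiv0$ and $0\le f\le F^{1/m}$. Such an $F$ belongs to $\Sub$, and it is positive and superharmonic in $D$. We associate with it
\[
g:=G_D(x,\cdot)\,,\qquad B(a):=\int_D\min\{g,a\}\,f\dV\quad(a>0)\,.
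\]
The function $B$ is positive, concave and nondecreasing. It satisfies $B(\infty)=F(x)$ and $B'(a)=\int_{\{g>a\}}f\dV$ for a.e.~$a$.

\begin{lem}\label{mean}
Let $F$ be an admissible potential, $a>0$ and $\theta\in(0,1)$. Then
\begin{equation}\label{m1}
F(x)^q\le L(1/a)+B(a)^q\,,
\end{equation}
\begin{equation}\label{m2}
a\int_{\{g\ge a\}}F^\theta\dV\le\frac{2\,\ell(1/a)}{(1-\theta)^2}\,B(a)^\theta\,.
\end{equation}
\end{lem}
\begin{proof}
Let $b$ be a regular value of $g$. The set $D_b:=\{g>b\}\subset\Omega_{1/b}(x)$ is regular, and its Green function with pole $x$ is $g-b$. Its harmonic measure seen from $x$ is therefore the probability measure $|\nabla g|\,dS$. Let $H$ be the continuous function that is harmonic in $D_b$ and equals $F$ elsewhere. Then
\begin{equation}\label{mv}
H(x)=\int_{\{g=b\}}F\,|\nabla g|\,dS=F(x)-\int_D(g-b)_+f\dV=B(b)\,.
\end{equation}
By Lemmas \ref{trunc} and \ref{comp}, $F(x)^q-H(x)^q\le L(1/b)$. By Sard's theorem we can let $b\downarrow a$, and \eqref{m1} follows.

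To prove \eqref{m2}, let $\phi:=(\min\{g,a\}-a/2)_+$. This is a Lipschitz function with compact support in $D\cap\Omega_{2/a}(x)$. Testing $-\Delta F\ge0$ with $\phi^2F^{\theta-1}$ gives
\[
\|\phi F^{\theta/2-1}\nabla F\|_2\le\frac2{1-\theta}\|F^{\theta/2}\nabla\phi\|_2\,,\qquad\textrm{whence}\qquad\|\nabla(\phi F^{\theta/2})\|_2\le\frac1{1-\theta}\|F^{\theta/2}\nabla\phi\|_2\,.
\]
By the definition of $\ell$,
\[
\frac{a^2}4\int_{\{g\ge a\}}F^\theta\dV\le\int_D\phi^2F^\theta\dV\le\frac{\ell(1/a)}{(1-\theta)^2}\int_{\{a/2<g<a\}}F^\theta|\nabla g|^2\dV\,.
\]
By the coarea formula, Jensen's inequality and \eqref{mv}, the last integral is at most $\int_{a/2}^aB(b)^\theta db\le\frac a2B(a)^\theta$.
\end{proof}

We can now prove the main result of this section.

\begin{pro}\label{slow}
There is a constant $C$ such that, for every $\sigma\ge1$ with $\ell(\sigma)<\infty$:
\begin{itemize}
\item[(a)] $L(\sigma)\le C\ell(\sigma)(1+\log\sigma)$;
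\item[(b)] $L(\sigma)\le L(\sigma')+C\ell(\sigma)\big(1+\log(\sigma/\sigma')\big)$ for $0<\sigma'\le\sigma$;
\item[(c)] there exists $z\in\Sub$ with $z\le\sigma\,\ell(\sigma)^{m'}\min\{G(x,\cdot),1\}$ and $z(x)^q\ge L(\sigma)-C\ell(\sigma)$.
\end{itemize}
\end{pro}
\begin{proof}
Write $\ell_*:=\ell(\sigma)$, so that $0<\ell(1)\le\ell_*<\infty$. For small $\varepsilon$ the set $\Omega_{2\varepsilon}(x)$ lies in a ball of radius $C\varepsilon^{1/N}$ about $x$, whence $\ell(\varepsilon)\le C\varepsilon^{2/N}$. Therefore
\begin{equation}\label{I}
\sum_{i\ge0}\ell(e^{-i})\le C\ell(1)\le C\ell_*\,.
\end{equation}

Let $D_0\Subset\Omega_\sigma(x)$ be regular and nonempty, and put $f:=w_{D_0}^{1/m}$. Choose a regular domain $D\ni x$ so large that $g>1/\sigma$ on $\overline{D_0}$. Then $F:=\G_D^f\ge w_{D_0}$, so $F$ is an admissible potential. By \eqref{m2} with $\theta=1/m$,
\[
aB'(a)\le C\ell(1/a)B(a)^{1/m}\ \textrm{ for a.e.~}a\,,\qquad B(1/\sigma)=\frac1\sigma\int_{\{g\ge1/\sigma\}}f\dV\le C\ell_*B(1/\sigma)^{1/m}\,.
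\]
That is, $(B^q)'(a)\le C\ell(1/a)/a$ and $B(1/\sigma)^q\le C\ell_*$. Integrating, and using \eqref{I} for $a\ge1$, we find
\begin{equation}\label{Bq}
B(a)^q\le C\ell_*\big(1+\log(\sigma a)\big)\quad\textrm{for }a\ge1/\sigma\,,\qquad F(x)^q\le C\ell_*(1+\log\sigma)\,.
\end{equation}
Since $w_{D_0}(x)\le F(x)$ and $D_0$ is arbitrary, this proves (a). Together with \eqref{m1} for $a=1/\sigma'$, it also proves (b).

For (c), choose $D_0$ with $w_{D_0}(x)^q\ge L(\sigma)-\ell_*$, and set
\[
K:=\sigma\ell_*^{m'}\,,\qquad\overline g:=\min\{g,1\}\,,\qquad E:=\{F>K\overline g\}\subset D\,,\qquad H:=\G_D^{f\mathbf 1_E}\,.
\]
The function $F-H$ is harmonic in $E$ and does not exceed $K\overline g$ outside $E$. As $\overline g$ is continuous and superharmonic in $D$, the maximum principle gives $F-H\le K\overline g$ everywhere. By Lemma \ref{trunc} and the subadditivity of the $q$-th power,
\[
z:=(F^q-H^q)^{m'}\in\Sub\,,\qquad z\le F-H\le K\min\{G(x,\cdot),1\}\,.
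\]
It remains to show that $H(x)\le C\ell_*^{m'}$.

Fix $\varepsilon>0$ with $\theta:=1/m+\varepsilon<1$. On $E$ we have $f\le F^\theta(K\overline g)^{-\varepsilon}$, and $f=0$ where $g\le1/\sigma$. We split $H(x)=\int_Egf\dV$ over the shells $\{a_i\le g<ea_i\}$, with $a_i:=e^i/\sigma$ and $i\ge0$. By \eqref{m2},
\[
H(x)\le C\sum_{i\ge0}\big(K\min\{a_i,1\}\big)^{-\varepsilon}\,\ell(1/a_i)\,B(a_i)^\theta\,.
\]
Note that $1+m'(\theta-\varepsilon)=m'$. By \eqref{Bq}, the terms with $a_i\le1$ contribute at most
\[
C\ell_*^{m'}\sum_{i\ge0}e^{-\varepsilon i}(1+i)^{m'\theta}\le C\ell_*^{m'}\,.
\]
By \eqref{I} and \eqref{Bq}, the others contribute at most
\[
CK^{-\varepsilon}\ell_*F(x)^\theta\le C\ell_*^{m'}\sigma^{-\varepsilon}(1+\log\sigma)^{m'\theta}\le C\ell_*^{m'}\,.\qedhere
\]
\end{proof}

\section{Asymptotics on general manifolds and on coverings: proofs}\label{Gen}

\subsection{Two-sided bounds for the potential of a solution}
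Let $u$ be a solution of \eqref{pme}. With $s$ as in \eqref{s}, define
\[
U(\cdot,t):=\G^{u(t)}\,,\qquad v(\cdot,s):=s\,u(\cdot,t)\,,\qquad Z(\cdot,s):=s\,U(\cdot,t)\,.
\]
The quantity that appears in our theorems is $v^{m-1}=(m-1)\,t\,u^{m-1}$.

Since $u(t)\in L^1\cap L^\infty$, the potential $U(\cdot,t)$ is finite and continuous. Letting $j\to\infty$ and $t_0\to0$ in \eqref{approx}, we see that $v$ is nondecreasing in $s$ and that $U(\cdot,t)=\int_t^\infty u^m\,dt'$. In particular $U$ is jointly continuous, $U_t=-u^m$ and $-\Delta U=u$. Moreover, as in \cite[Lemma 6.1]{GMP},
\begin{equation}\label{U0}
U(\cdot,t)\uparrow\G^\mu\quad\textrm{everywhere as }t\downarrow0\,.
\end{equation}
Indeed, for $\phi\in C_c^\infty(M)$ the function $\G^\phi$ is bounded and continuous, so the initial condition gives \eqref{U0} almost everywhere. Two superharmonic functions that agree almost everywhere coincide.

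Changing variables we get $Z(\cdot,s)=s\int_s^\infty v^m(\cdot,\sigma)\,\sigma^{-2}d\sigma$. The monotonicity of $v$ then yields
\begin{equation}\label{taub}
Z(\cdot,s_1)-\frac{s_1}s\,Z(\cdot,s)\le v^m(\cdot,s)\le Z(\cdot,s)\qquad\textrm{for }0<s_1\le s\,.
\end{equation}

\begin{pro}\label{pot}
\emph{(i)} For all $x\in M$ and $s,\sigma>0$,
\begin{equation}\label{Zup}
Z(x,s)^q\le\min\Big\{P_M(x)\,,\ \ P_{\Omega_\sigma^\mu}(x)+(s/\sigma)^q\,,\ \ L_x(s)+\mu(M)^q\Big\}\,.
\end{equation}
\emph{(ii)} If $z\in\Sub$ and $z\le s_0\,\G^\mu$, then
\begin{equation}\label{Zlow}
Z(\cdot,s)\ge\big[1+(s_0/s)^{m-1}\big]^{-\frac1{m-1}}z\qquad\textrm{for all }s>0\,,
\end{equation}
\begin{equation}\label{vlow}
v^m(\cdot,s)\ge z-\frac1{m-1}\Big(\frac{s_0}{s_1}\Big)^{m-1}z-\frac{s_1}s\,Z(\cdot,s)\qquad\textrm{for }0<s_1\le s\,.
\end{equation}
\end{pro}
\begin{proof}
(i) Take $0<t_0<t$ and $u_j$ as in \eqref{approx}, with $x\in D_j$. Put
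\[
\tilde s:=[(m-1)(t-t_0)]^{\frac1{m-1}}\,,\qquad f:=\tilde s\,u_j(t)\,,\qquad F:=\G_{D_j}^f\,.
\]
By \eqref{approx},
\[
F\ge\tilde s\,u_j^m(t)\int_t^\infty\Big(\frac{t-t_0}{t'-t_0}\Big)^{m'}dt'=f^m\,.
\]
So $F$ is either zero or an admissible potential, and $F^q\le P_M$ by Lemma \ref{comp}. Outside $\Omega_\sigma^\mu$ we have $F\le s\,\G^\mu\le s/\sigma$. Lemma \ref{trunc} with $H=s/\sigma$ and Lemma \ref{comp} then give $F^q\le P_{\Omega_\sigma^\mu}+(s/\sigma)^q$. Finally $B(1/s)\le\|f\|_1/s\le\mu(M)$, so that $F(x)^q\le L_x(s)+\mu(M)^q$ by \eqref{m1}. We obtain \eqref{Zup} by letting $j\to\infty$ and then $t_0\to0$.

(ii) Let $a(t):=[s_0^{m-1}+(m-1)t]^{-1/(m-1)}$, which solves $a'=-a^m$. For $\varepsilon>0$ set
\[
\Phi:=a(t)z-U-\varepsilon(1+t)\,.
\]
This function is negative outside the support of $z$. By \eqref{U0} and Dini's theorem, $(z/s_0-U(\cdot,t))_+\to0$ uniformly as $t\to0$, so $\Phi<0$ for small $t$. If $\Phi$ is not always negative, there are a first time and a point at which it vanishes. There $\Phi_t\ge0$, that is, $u^m\ge a^mz+\varepsilon$. On the other hand, the point is a spatial maximum and $-\Delta\Phi\le az^{1/m}-u$. Hence (V) gives $u\le az^{1/m}$ there, a contradiction.

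Thus $U\ge a(t)z$, which is \eqref{Zlow}. Inequality \eqref{vlow} follows from \eqref{Zlow} at $s_1$, from \eqref{taub} and from the bound $(1+\rho)^{-1/(m-1)}\ge1-\rho/(m-1)$.
\end{proof}

\subsection{Proofs of the results on the asymptotic profile}

\begin{proof}[Proof of Theorem \ref{thmA}]
(i) The bound on $L_x(s)$ is Proposition \ref{slow}(a). By \eqref{taub} and \eqref{Zup},
\[
v^{m-1}(x,s)\le Z(x,s)^q\le L_x(s)+\mu(M)^q\,.
\]
This gives one half of \eqref{eA}, because $\ell_*:=\ell_x(s)\ge\ell_x(1)>0$.

For the other half, put
\[
A:=2+\ell_*+L_x(s)\,,\qquad n:=2m'+\frac{m'}{m-1}\,,\qquad\sigma:=sA^{-n}\,.
\]
If $\sigma<1$, then $L_x(s)\le C\ell_*(1+\log s)\le C\ell_*\log A$ and there is nothing to prove. Otherwise take $z$ from Proposition \ref{slow}(c). After multiplying it by a constant in $[0,1]$, we may assume that $z(x)^q=[L_x(\sigma)-C\ell_*]_+$.

By \eqref{lowG} we have $z\le s_0\G^\mu$ with $s_0=C\sigma A^{m'}$. We apply \eqref{vlow} with $s_1=sA^{-m'}$. Since $z(x)\le A^{m'}$, $Z(x,s)\le CA^{m'}$ and $(s_0/s_1)^{m-1}\le CA^{-m'}$, we get $v^m(x,s)\ge z(x)-C$. By Proposition \ref{slow}(b),
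\[
v^{m-1}(x,s)\ge L_x(\sigma)-C\ell_*\ge L_x(s)-C\ell_*\log A\,.
\]

(ii) Each compact set lies in $\Omega_s(x)$ for large $s$, so $L_x(s)\to P_M(x)$. By \eqref{taub} and \eqref{Zup}, $v^m\le w_M$. Conversely, any $z\in\Sub$ satisfies $z\le s_0\G^\mu$ for some $s_0$, and $Z(x,s)/s=U(x,t)\to0$. Letting $s\to\infty$ and then $s_1\to\infty$ in \eqref{vlow}, we find $\lim_{s\to\infty}v^m(x,s)\ge z(x)$. The supremum of $z(x)$ over $\Sub$ is $w_M(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
In case (a) the manifold is nonparabolic and $\ell_x\le1/\lambda_1(M)$. If $L_x$ is unbounded we use Theorem \ref{thmA}(i), and otherwise Theorem \ref{thmA}(ii).

In case (b), Laplacian comparison gives $c\,r^\gamma\le\Delta r\le Cr^\gamma$ for $r\ge1$ (see \cite{GMV}), and $\Delta r\ge(N-1)/r$ everywhere. Recall that $\Delta r\ge\delta>0$ in an open set implies $\lambda_1\ge\delta^2/4$ for that set \cite{Ch}. This justifies the example in (a), and it reduces the range $\gamma\ge0$ to (a).

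Let $\gamma\in(-1,0)$. For large $r$, the function $\exp(-Ar^{1+\gamma})$ is superharmonic if $A$ is small and subharmonic if $A$ is large. Hence $M$ is nonparabolic, and $-\log G(x,\cdot)$ is comparable to $r^{1+\gamma}$ at infinity. With $R:=(\log s)^{1/(1+\gamma)}$ and $s$ large, we deduce that
\[
B(o,cR)\subset\Omega_s(x)\subset\Omega_{2s}(x)\subset B(o,CR)\,.
\]
In the last ball $\Delta r\ge cR^\gamma$, so $\ell_x(s)\le CR^{-2\gamma}$. Since $\Delta(1+r^2)^{(1-\gamma)/2}\le C$, we have $E_{B(o,cR)}(x)\ge cR^{1-\gamma}$. Lemma \ref{exit} and Theorem \ref{thmA}(i) then give $cR^{1-\gamma}\le L_x(s)\le CR^{1-\gamma}$. The right-hand side of \eqref{eA}, divided by $L_x(s)$, is thus $O(R^{-1-\gamma}\log R)$, which tends to zero.
\end{proof}

\begin{lem}\label{size}
Let $\overline p(t):=\sup_{x,y}p_t(x,y)$ and $s\ge2$.

\emph{(i)} If $\overline p(t)\le Ce^{-ct}$ for $t\ge1$, then $\Lambda(s)\le C\log s$.

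\emph{(ii)} If $\overline p(t)\le Ct^{-n/2}$ for $t\ge1$, with $n>2$, then $\mathcal V(\Omega_s^\mu)\le Cs^{\frac n{n-2}}$ and $\Lambda(s)\le Cs^{\frac2{n-2}}$.
\end{lem}
\begin{proof}
If $E$ is a set of finite volume $V$, then $\G^{\mathbf 1_E}\le\Theta(V):=\int_0^\infty\min\{1,V\overline p(t)\}\,dt$. If moreover $E\subset\Omega_s^\mu$, then
\[
V\le s\int_E\G^\mu\dV\le s\,\mu(M)\,\Theta(V)\,.
\]
In case (i) we have $\Theta(V)\le C\log(2+V)$, so $V\le Cs^2$. In case (ii) we have $\Theta(V)\le C(1+V^{2/n})$, so $V\le Cs^{n/(n-2)}$. As $E$ is arbitrary, the same bounds hold for $\mathcal V(\Omega_s^\mu)$. Finally, $\Lambda(s)\le2+\Theta(\mathcal V(\Omega_s^\mu))$ by \eqref{up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Write $\Lambda=\Lambda(s)\ge2$. From \eqref{taub} and \eqref{Zup} we get $v^{m-1}\le Z^q\le P_{\Omega_s^\mu}+1\le\Lambda$, which contains the upper bound.

Let $z\in\Sub$ vanish outside $\Omega_\sigma^\mu$, where $\sigma=s\Lambda^{-k}$. Then $z\le\Lambda^{m'}$, and so $z\le s_0\G^\mu$ with $s_0=\sigma\Lambda^{m'}$. By \eqref{vlow} with $s_1=s\Lambda^{-m'-1}$,
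\[
v^m(\cdot,s)\ge z-\frac{\Lambda^{m'-(m-1)(k-2m'-1)}}{m-1}-\frac12\ge z-1\,,
\]
provided $k$ is large in terms of $m$. Taking the supremum over $z$ we obtain the lower bound. The last assertion follows from heat kernel comparison and Lemma \ref{size}(i).
\end{proof}

\subsection{The entropy formula: proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Since $\log s\sim\log t/(m-1)$, we must show that $v^{m-1}(x,s)/\log s$ and $\sup_Mv^{m-1}(\cdot,s)/\log s$ tend to $q/h$. The final assertion then follows from (C2). If $h>0$, then (C2), (C3) and Lemma \ref{size} give
\begin{equation}\label{sub}
\mathcal V(\Omega_s^\mu)\le C_\varepsilon s^{1+\varepsilon}\,,\qquad\Lambda(s)\le C_\varepsilon s^\varepsilon\qquad\textrm{for all }\varepsilon>0,\ s\ge2\,.
\end{equation}

\emph{Upper bound.} We may assume that $h>0$. Fix $\varepsilon\in(0,h/2)$ and let $T:=(1+\varepsilon)\log s/(h-2\varepsilon)$. Any point $y$ is sent by some $\iota\in\Gamma$ into a fixed ball centred at $o$. By (C4), (C1) and \eqref{sub},
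\[
e^{T\Delta}\mathbf 1_{\Omega_s^\mu}(y)\le C\int_{\iota(\Omega_s^\mu)}p_{T+1}(o,\cdot)\dV\le o(1)+Ce^{-(h-\varepsilon)T}s^{1+\varepsilon}=o(1)
\]
as $s\to\infty$, uniformly in $y$. By \eqref{up}, $\sup_MP_{\Omega_s^\mu}\le(1+o(1))\,qT$. We use Theorem \ref{thmB} and let $\varepsilon\to0$ to conclude that $\limsup_{s\to\infty}\sup_Mv^{m-1}/\log s\le q/h$.

\emph{Lower bound.} Fix $\varepsilon\in(0,1)$. By \eqref{low},
\[
L_x(\sigma)\ge q(1-\varepsilon)\int_{\Omega_{\varepsilon\sigma}(x)}G(x,\cdot)\dV=q(1-\varepsilon)\int_0^\infty\!\!\int_{\Omega_{\varepsilon\sigma}(x)}p_t(x,\cdot)\dV\,dt\,.
\]
If $1\le t\le\log(c\varepsilon\sigma)/(h+\varepsilon)$, then by (C4) the set $\Omega_{\varepsilon\sigma}(x)$ contains $\{p_t(x,\cdot)>e^{-(h+\varepsilon)t}\}$. Hence (C1) yields $\liminf L_x(\sigma)/\log\sigma\ge q(1-\varepsilon)/(h+\varepsilon)$. By \eqref{lowG}, $\Omega_\sigma^\mu\supset\Omega_{c\sigma}(x)$ for large $\sigma$. Therefore
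\begin{equation}\label{Plow}
\liminf_{\sigma\to\infty}\frac{P_{\Omega_\sigma^\mu}(x)}{\log\sigma}\ge\frac qh\,.
\end{equation}
If $h>0$ we conclude by Theorem \ref{thmB}, since $\log(s\Lambda(s)^{-k})\sim\log s$ by \eqref{sub}.

Suppose that $h=0$. By (C3) and Lemma \ref{size}, $\Lambda(\sigma)\le C\sigma^2$ for $\sigma\ge2$. Let $\delta:=1/(2m'+1)$ and let $s$ be large. Then \eqref{Zup} with $\sigma=s^\delta$ gives $Z(\cdot,s)\le Cs^{1-\delta}$. Now take $\sigma:=s^{\delta^2}$. Every $z\in\Sub$ that vanishes outside $\Omega_\sigma^\mu$ satisfies
\[
z\le\sigma\Lambda(\sigma)^{m'}\G^\mu\le Cs^\delta\,\G^\mu\,.
\]
By \eqref{Zlow} at $s_1=s^\delta$ and \eqref{taub}, $v^m(\cdot,s)\ge c\,z-C$. Thus $v^{m-1}(x,s)\ge c\,P_{\Omega_\sigma^\mu}(x)-C$, and \eqref{Plow} shows that $v^{m-1}(x,s)/\log s\to\infty$.
\end{proof}

\section{Proofs of the results in pinched negative curvature}\label{Pin}

In this section $M$ is pinched, $\mu$ has compact support, and constants do not depend on the space variable.

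\subsection{Formal strategy}
Put $\tau:=\log s$. Then $v_\tau=\Delta(v^m)+v$. Where it is positive, the function $\Pi=v^{m-1}$ therefore solves
\begin{equation}\label{N}
\mathcal N[\Pi]:=\Pi_\tau-\Pi\,\big(m\Delta\Pi+m-1\big)-m'|\nabla\Pi|^2=0\,.
\end{equation}
We look for $\Pi\approx\alpha\zeta+\beta\log\zeta$, where $\zeta=\tau+Y(x)$ and $Y$ is a bounded perturbation of $-d_G(o,\cdot)$. The terms of order $\zeta$ in \eqref{N} cancel if $\Delta Y$ is the right negative constant. The terms of order one involve $|\nabla Y|^2$, which oscillates. A second corrector replaces it by its mean value, and this determines $\beta$. On a general pinched manifold we only arrange that $\Delta Y$ lies between two negative constants, which is enough for Theorem \ref{thmC}.

\subsection{Construction of the correctors}

\begin{lem}\label{Y}
There is $Y\in C^\infty(M)$ such that
\begin{equation}\label{eY}
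|Y+d_G(o,\cdot)|\le C\,,\qquad|\nabla Y|\le C\,,\qquad c\le-\Delta Y\le C\,.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{grom}, a segment $[y,z]$ passes within distance $(y|z)_o+C$ of $o$. So \eqref{dG} and \eqref{anc} give
\[
|d_G(y,z)-d_G(y,o)-d_G(o,z)|\le C\big(1+(y|z)_o\big)\,.
\]
Letting $z\to\xi$ we get $|\kk(y,\xi)+d_G(o,y)|\le C(1+(y|\xi)_o)$. By \eqref{vis}, the smooth function
\[
Y_0:=\int_{\partial M}\kk(\cdot,\xi)\,d\nu(\xi)
\]
satisfies the first two conditions in \eqref{eY}. Moreover $f_0:=-\Delta Y_0=\int|\nabla\kk|^2d\nu$ is nonnegative and bounded.

Given $y$ and $\xi$, let $y'$ be the point at distance $R$ from $y$ such that $y$ lies on the ray from $y'$ to $\xi$. By \eqref{anc} and \eqref{dG}, we can fix $R$, independently of $y$ and $\xi$, so that $\kk(y,\xi)-\kk(y',\xi)\ge1$. Since $|\nabla\kk|\le C$, the values of $\kk(\cdot,\xi)$ on two balls of fixed radius about $y$ and $y'$ differ by at least $1/2$. The Poincar\'e inequality in $B(y,R+1)$ then gives $\int_{B(y,R+1)}|\nabla\kk(\cdot,\xi)|^2\dV\ge c$. Hence $\int_{B(y,R+1)}f_0\dV\ge c$ for all $y$.

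Let $f_1:=\int_0^\infty e^{-t}e^{t\Delta}f_0\,dt$, which solves $f_1-\Delta f_1=f_0$. It is bounded, and $f_1\ge c$ by the lower bound on the heat kernel. By \eqref{grad}, $|\nabla f_1|\le C$. The function $Y:=Y_0-f_1$ satisfies $-\Delta Y=f_1$, and so it has the required properties.
\end{proof}

\begin{lem}\label{Ypsi}
Let $M$ be the universal covering of a compact negatively curved manifold, and put $\kappa:=\Sigma^2/2$. Then $Y$ in \eqref{eY} can be chosen so that, for some $\psi\in C^\infty(M)$,
\begin{equation}\label{epsi}
\Delta Y=-h\,,\qquad\Delta\psi=|\nabla Y|^2-\kappa\,,\qquad|\psi|+|\nabla\psi|\le C\,.
\end{equation}
\end{lem}
\begin{proof}
Let $\chi$ be as in (L3); it exists by (L1) and (L2). Then $\Delta(\kk+\chi)=-h$. Applying \eqref{grad} to $\chi(\cdot,\xi)$ and to $\chi(\cdot,\xi)-\chi(\cdot,\eta)$, we see that $W:=\nabla\kk+\nabla\chi$ is H\"older. By (L2) and (L3) there is a bounded $\Psi$ with $\Delta\Psi=|W|^2-\kappa$. By elliptic regularity, the derivatives of $\kk$, $\chi$ and $\Psi$ in the first variable are locally bounded, uniformly in $\xi$. We can therefore differentiate under the integral sign.

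Set $Y:=Y_0+\int\chi(\cdot,\xi)\,d\nu(\xi)$. This function satisfies \eqref{eY}, $\Delta Y=-h$ and $\nabla Y=\int W\,d\nu$. Consider
\[
J(y):=\int|W(y,\xi)|^2d\nu(\xi)-|\nabla Y(y)|^2=\frac12\iint|W(y,\xi)-W(y,\eta)|^2\,d\nu(\xi)\,d\nu(\eta)\,.
\]
Since $(\xi|o)_y=r(y)-(y|\xi)_o$, inequality \eqref{grom} gives
\[
e^{-\varepsilon(\xi|\eta)_y}\le Ce^{-\varepsilon r(y)}\big(e^{\varepsilon(y|\xi)_o}+e^{\varepsilon(y|\eta)_o}\big)\,.
\]
By \eqref{vis} we conclude that $0\le J\le Ce^{-\varepsilon r}$ for some $\varepsilon\in(0,b_1/2]$. As $\Delta r\ge b_1$, we have $-\Delta e^{-\varepsilon r}\ge\varepsilon(b_1-\varepsilon)e^{-\varepsilon r}$, and so $\G^J$ is bounded. Thus
\[
\psi:=\int\Psi(\cdot,\xi)\,d\nu(\xi)+\G^J
\]
is bounded and solves $\Delta\psi=|\nabla Y|^2-\kappa$. Its gradient is bounded by \eqref{grad}.
\end{proof}

From now on $\zeta:=\tau+Y(x)$. By \eqref{eY},
\begin{equation}\label{zX}
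(m-1)\,\zeta=X+O(1)\,.
\end{equation}
By \eqref{dG}, $Y$ is bounded above and tends to $-\infty$ at infinity. Since $\mu$ has compact support, \eqref{dG} also shows that $\G^\mu$ is comparable to $G(o,\cdot)$ outside a compact set. Therefore
\begin{equation}\label{GY}
c\,e^Y\le\min\{\G^\mu,1\}\le Ce^Y\quad\textrm{in }M\,.
\end{equation}

\subsection{Uniform asymptotics and location of the free boundary}

\begin{proof}[Proof of Theorem \ref{thmC}]
\emph{Upper bound.} Let $s>1$. By \eqref{GY}, $\zeta\ge-C$ in $\Omega_s^\mu$. If $A$ is a large constant, the function $\overline w:=[A(\zeta+A)]^{m'}$ is positive in $\Omega_s^\mu$ and satisfies there
\[
-\Delta\overline w=m'A\,\overline w^{1/m}\Big[-\Delta Y-\frac{(m'-1)|\nabla Y|^2}{\zeta+A}\Big]\ge\overline w^{1/m}\,.
\]
By Lemma \ref{comp}, \eqref{taub} and \eqref{Zup},
\begin{equation}\label{Pup}
v^{m-1}\le Z^q\le P_{\Omega_s^\mu}+1\le C(1+\zeta_+)\,.
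\end{equation}

\emph{Lower bound.} For any $s>0$, the function $z:=(\varepsilon\zeta_+)^{m'}$ has compact support, and $-\Delta z\le C\varepsilon z^{1/m}$ where it is positive. Also $z\le C\varepsilon^{m'}se^Y$. So for a small $\varepsilon$, independent of $s$, we have $z\in\Sub$ and $z\le s\,\G^\mu$. By \eqref{Zlow}, $Z\ge c\,\zeta_+^{m'}$ for all $s>0$. Now \eqref{taub} with $s_1=e^{-R}s$ and \eqref{Pup} give, for $s>1$,
\[
v^m\ge c\,(\zeta-R)_+^{m'}-Ce^{-R}(1+\zeta_+)^{m'}\,.
\]
Fixing $R$ large, we conclude that $v^{m-1}\ge c\,\zeta$ wherever $\zeta\ge2R$. By \eqref{zX}, this is the first inequality in \eqref{eC1}.

\emph{The support.} We claim that there is $C_1$ such that $u(x,t)=0$ whenever $s>1$ and $\zeta\le-C_1$. Together with \eqref{Pup}, this gives the second inequality in \eqref{eC1}.

At such a point $Y(x)\le-C_1$. If $C_1$ is large, the closed ball $\overline B$ of radius $1$ about $x$ is thus disjoint from $\operatorname{supp}\mu$, and $s\,\G^\mu\le Ce^{-C_1}$ on $\overline B$ by \eqref{GY}. On $\overline B\times(0,t]$ consider
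\[
V(y,t'):=\G^\mu(y)-U(y,t')=\int_0^{t'}u^m(y,t'')\,dt''\,.
\]
This function is continuous and satisfies $V_{t'}=u^m$, $\Delta V=u$ and $V\le\G^\mu$. By Dini's theorem it tends to zero uniformly as $t'\to0$. Fix $n\ge3$ with $(n-2)m\ge n-1$, and let
\[
\overline V:=\frac\delta s\,\varrho^n\,,\qquad\varrho(y,t'):=\Big(d(x,y)^2+\frac{t'}{2t}-\frac12\Big)_+\le1\,.
\]
We have $\overline V_{t'}=\frac12n(m-1)\delta s^{-m}\varrho^{n-1}$ and $(\Delta\overline V)_+^m\le C\delta^ms^{-m}\varrho^{n-1}$. So we can fix $\delta>0$, independently of $x$ and $t$, such that $\overline V_{t'}\ge(\Delta\overline V)_+^m$. If $C_1$ is large, then $V\le2^{-n}\delta/s\le\overline V$ on $\partial B$.

Suppose that $V-\overline V-\varepsilon(1+t')$ vanishes somewhere, for some $\varepsilon>0$. Its first zero lies in the open ball. There $u^m\ge\overline V_{t'}+\varepsilon$, while $u\le\Delta\overline V$ by (V). These inequalities are incompatible, so $V\le\overline V$. In particular $V(x,t)=0$, and the claim follows.

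\emph{The free boundary.} By \eqref{eC1}, $u>0$ where $X>C$ and $u=0$ where $X\le-C$. By \eqref{dG} and \eqref{anc}, the continuous function $X(\cdot,t)$ decreases by at least $cR-C$ along any portion of length $R$ of a ray issuing from $o$. Moving along such rays, we see that for large $t$ each of the sets $\partial\{u(\cdot,t)>0\}$ and $\{X(\cdot,t)=0\}$ lies within bounded distance of the other.

\emph{Proof of \eqref{eC2}.} Let $\sigma=s\Lambda(s)^{-k}$ be as in Theorem \ref{thmB}. For large $s$ we have $\sigma>1$ and $\log(s/\sigma)\le C\log\log s$. Outside $\Omega_\sigma^\mu$, \eqref{GY} gives $\zeta\le\log(s/\sigma)+C$. Hence $P_{\Omega_s^\mu}\le C\log\log s$ there, by \eqref{Pup}. If $z\in\Sub$ vanishes outside $\Omega_s^\mu$, then $(z^q-C\log\log s)_+^{m'}$ belongs to $\Sub$ and vanishes outside $\Omega_\sigma^\mu$. By Lemma \ref{comp},
\[
P_{\Omega_s^\mu}\le P_{\Omega_\sigma^\mu}+C\log\log s\quad\textrm{in }M\,,
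\]
and \eqref{eC2} follows from \eqref{eB}.
\end{proof}

\subsection{The two-term expansion}

\begin{proof}[Proof of Theorem \ref{thmE}]
Let $Y$, $\psi$ and $\kappa$ be as in Lemma \ref{Ypsi}. Set
\[
\alpha:=\frac{m-1}{mh}\,,\qquad\beta:=\frac1{mh}\Big(\frac\kappa h-1\Big)\,,\qquad\Pi_\pm(x,\rho):=\alpha\rho+\beta\log\rho-\frac\alpha{m-1}\,\frac{\psi(x)}\rho\mp\rho^{-1/2}\,.
\]
We evaluate $\Pi_\pm$ at $\rho=\zeta+\mathrm{const}$. By \eqref{eY} and \eqref{epsi}, as $\rho\to\infty$ and uniformly in $x$,
\[
\Pi_\pm=\alpha\rho+O(\log\rho)\,,\qquad\partial_\tau\Pi_\pm=\alpha+O(\rho^{-1})\,,\qquad|\nabla\Pi_\pm|^2=\alpha^2|\nabla Y|^2+O(\rho^{-1})\,.
\]
Since $m\alpha h=m-1$, we also have
\[
m\Delta\Pi_\pm+m-1=-\frac{m\beta h+m'\alpha\,(|\nabla Y|^2-\kappa)}\rho\mp\frac{mh}2\,\rho^{-3/2}+O(\rho^{-2})\,.
\]
When these expressions are inserted in \eqref{N}, the terms containing $|\nabla Y|^2$ cancel. Using $m'\alpha=1/h$, we are left with
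\begin{equation}\label{NPi}
\mathcal N[\Pi_\pm]=\alpha\Big(1+m\beta h-\frac\kappa h\Big)\pm\frac{m-1}2\,\rho^{-1/2}+O\Big(\frac{\log\rho}\rho\Big)\,.
\end{equation}
The first term vanishes by the choice of $\beta$. So there is $\rho_->1$ such that, for $\rho\ge\rho_-$, both functions $\Pi_\pm$ are positive and $\mathcal N[\Pi_-]<0<\mathcal N[\Pi_+]$.

Let $Q:=\{(x,\tau):\ \zeta\ge R\}$. The sets $Q\cap\{\tau\le T\}$ are compact. If $R$ is large, then $Q$ contains only times at which \eqref{eC1} holds. By the lower bound in \eqref{eC1}, we can fix $R$ so that $v^{m-1}>\Pi_-(x,\rho_-)$ on $\{\zeta=R\}$. By the upper bound, we can then fix $\rho_+\ge\rho_-$ so that $v^{m-1}<\Pi_+(x,\rho_+)$ on $\{\zeta=R\}$. We claim that
\begin{equation}\label{sand}
\Pi_-(x,\zeta-R+\rho_-)<v^{m-1}<\Pi_+(x,\zeta-R+\rho_+)\qquad\textrm{in }Q\,.
\end{equation}
If not, take a point of $Q$ with least $\tau$ at which \eqref{sand} fails. It lies in the open set $\{\zeta>R\}$, and $v^{m-1}$ touches one of the barriers there. In particular $v$ is positive, and hence smooth, near that point. If the barrier is $\Pi_+$, then at the point the values and the gradients agree, $\partial_\tau\Pi_+\le\partial_\tau v^{m-1}$ and $\Delta\Pi_+\ge\Delta v^{m-1}$. This gives $\mathcal N[\Pi_+]\le\mathcal N[v^{m-1}]=0$, a contradiction. The case of $\Pi_-$ is symmetric.

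By \eqref{sand} in $Q$, and by \eqref{Pup} outside $Q$, for $s>1$ we have
\[
v^{m-1}=\alpha\,\zeta_++\beta\log(1+\zeta_+)+O(1)\,.
\]
Multiplying by $mh$ and using \eqref{zX}, we obtain \eqref{eE}.

At a fixed point $x$ we have $X=\log t+O(1)$. Hence $t\,u^{m-1}(x,t)-c\log t$ is bounded for some $c$ if and only if $\Sigma^2=2h$. By (L4) and \cite{FL,BFL,BCG}, this happens if and only if $M$ is a symmetric space of rank one.
\end{proof}

\begin{oss}\label{sharp}\rm
The same computation shows that the error term in \eqref{eA} is sharp on every manifold as in Theorem \ref{thmE}, and in particular on $\mathbb H^N$. Let $\mathcal N_0$ be the operator \eqref{N} without the term $\Pi_\tau$. For $\Pi>0$, the inequality $\mathcal N_0[\Pi]\le0$ means that $-\Delta\Pi^{m'}\le(\Pi^{m'})^{1/m}$. It remains true, in the positivity set, if a positive constant is subtracted from $\Pi$.

By \eqref{NPi}, $\mathcal N_0[\Pi_-]<0$ for $\rho\ge\rho_0$, with $\rho_0$ large, once $\beta$ is replaced by $\beta+1/(mh)$. Take $\rho=\zeta$, and $\rho_0$ so large that $\{\zeta\ge\rho_0\}\subset\Omega_s(o)$. For $C$ large, the function equal to $(\Pi_--C)_+^{m'}$ in $\{\zeta\ge\rho_0\}$ and to zero elsewhere belongs to $\Sub$. By Lemma \ref{comp} and \eqref{sand},
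\[
L_o(s)\ge(m-1)\,t\,u^{m-1}(o,t)+\frac1{mh}\log\log t-C\qquad\textrm{for large }t\,.
\]
\end{oss}

\end{document}
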